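# Near-optimal simulation of local Hamiltonians and Lindbladians without a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haah, Hastings, Kothari and Low simulate a lattice Hamiltonian on $N$ qubits for time $t$ to error $\varepsilon$ with $Nt\,\mathrm{polylog}(Nt/\varepsilon)$ gates. We show that the lattice is unnecessary. The same gate count, with depth $t\,\mathrm{polylog}(Nt/\varepsilon)$, is achievable for Hamiltonians and Lindbladians on every bounded-degree interaction hypergraph. It is also achievable for efficiently computable interactions and jump operators whose norms decay as $r^{-\alpha}$ in dimension $d\le\alpha$. The method has parallels with the weighted-space cubature strategy of Dörsek, Teichmann and Velušček.

## 1. Introduction

Fix $k$. For $\gamma=1,\dots,\Gamma$, let $X_\gamma\subset[N]$ be a nonempty set of at most $k$ qubits, with repetitions allowed. Let $H_\gamma=H_\gamma^\dagger$ and $L_\gamma$ act on $X_\gamma$. Put $H=\sum_\gamma H_\gamma$ and
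$$\mathcal L\rho=-i[H,\rho]+\sum_\gamma\Big(L_\gamma\rho L_\gamma^\dagger-\tfrac12\{L_\gamma^\dagger L_\gamma,\rho\}\Big).$$
Circuits use ancillas, resets, and two-qubit gates between arbitrary pairs. No oracle or quantum RAM is free.

### Previous results

For finite-range interactions on Euclidean lattices, $Nt\,\mathrm{polylog}(Nt/\varepsilon)$ gates suffice for Hamiltonians [2]. This was recently extended to Lindbladians [3–5]. The method of [2] cuts space into blocks of logarithmic radius. It fails on expanders, where such blocks have polynomial size, and for power-law interactions, where the cutting error decays only polynomially.

To my knowledge, the best bounds outside that setting were as follows.

- **Bounded-degree Hamiltonians.** Product formulas give $Nt(Nt/\varepsilon)^{o(1)}$ gates [6]. Multi-product formulas give $N^{1+1/(p+1)}t\,\mathrm{polylog}(Nt/\varepsilon)$ for each fixed order $p$ [7].
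- **Power-law Hamiltonians.** For $\alpha>2d$, one has $\tilde O(Nt(Nt/\varepsilon)^{2d/(\alpha-d)})$ gates [8]. The bound $Nt(Nt/\varepsilon)^{o(1)}$ is known for sufficiently fast decay or low-rank couplings [9].
- **Bounded-degree Lindbladians.** Block-encoding methods give $N^2t\,\mathrm{polylog}(Nt/\varepsilon)$ gates [10, 11]. Second-order product formulas give $(Nt)^{3/2}\varepsilon^{-1/2}$, and extrapolation improves the precision dependence for observables [12]. The long-range case is listed as open in [13].

### New results

Below, "polylog" means a polynomial in $\log(2+N+\Gamma+gt+1/\varepsilon)$.

**Theorem 1.** Suppose that for every qubit $v$,
$$\sum_{\gamma:\,v\in X_\gamma}\|H_\gamma\|\le g,\qquad \sum_{\gamma:\,v\in X_\gamma}\|L_\gamma\|\le\sqrt g .$$
Then $e^{t\mathcal L}$ is implemented to diamond-norm error $\varepsilon$ by an explicit circuit with
$$\text{depth }(1+gt)\,\mathrm{polylog}\qquad\text{and}\qquad (N+\Gamma)(1+gt)\,\mathrm{polylog}\text{ gates}.$$
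If all $L_\gamma$ vanish, the circuit is unitary and approximates $e^{-iHt}$ in operator norm, with ancillas restored.

For succinctly described systems, the dependence on $\Gamma$ can be removed. Call the system **$(g,S)$-accessible** if there are numbers $p_\gamma$ with $\|H_\gamma\|\le gp_\gamma$ and $\|L_\gamma\|\le\sqrt g\,p_\gamma$, and classical polylog-time algorithms that do the following using a table of $S\le\mathrm{poly}(N,\Gamma)$ words:

- Given $v$ and fair coins, output each $\gamma$ with $v\in X_\gamma$ with probability exactly $p_\gamma$, and otherwise output $\bot$.
- Given $\gamma$, compute $X_\gamma$ and the matrices $H_\gamma/(gp_\gamma)$ and $L_\gamma/(\sqrt g\,p_\gamma)$ to any polylog number of bits.

**Theorem 2.** For a $(g,S)$-accessible system, the conclusions of Theorem 1 hold with $(N+S)(1+gt)\,\mathrm{polylog}$ gates.

**Corollary 3.** For $t\ge1$, depth $t\,\mathrm{polylog}(Nt/\varepsilon)$ and $Nt\,\mathrm{polylog}(Nt/\varepsilon)$ gates suffice in each of these cases.

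(a) Each qubit lies in $O(1)$ terms, each of norm $O(1)$. The hypergraph is otherwise arbitrary.

(b) The qubits form a cube in $\mathbb Z^d$. Each site carries $O(1)$ bounded terms. Each pair $u\ne v$ carries $O(1)$ terms with $\|H_\gamma\|,\|L_\gamma\|=O(|u-v|^{-\alpha})$, where $\alpha\ge d$. All matrix entries are computable in polylog time.

Applied interval by interval, (a) covers the piecewise constant Hamiltonians for which $\tilde\Omega(Nt)$ gates are necessary [2]. In that sense it is optimal up to logarithms.

The worst-case lower bounds of [14] led their authors to suggest that power-law systems require gate counts polynomial in $1/\varepsilon$. By (b), no such cost arises for efficiently computable couplings, even at near-linear cost in $N$.

The polylogarithmic exponents are large and not optimized. Also, the dissipative hypothesis sums amplitudes rather than rates. Thus (b) covers rates $\|L_\gamma\|^2=O(r^{-2d})$, but not all summable rates.

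### Method

Cubature on Wiener space replaces an evolution by a positively weighted average of simple evolutions, matched to high order. Dörsek, Teichmann and Velušček [1] make this work when uniform bounds fail. They pass to the *moving frame* of a unitary dilation, cancel the dangerous fluctuation by a *weak symmetry* condition, and prove stability relative to a *weight function*. We use a weight function in their manner in Lemma 7, and the steps below have parallels with their strategy.

1. We write a Hamiltonian as an average of very sparse ones and dilate the average to a superposition.
2. In a rotating frame, a high-order symmetry condition cancels the fluctuations about the average.
3. A weighted stability estimate shows that the sparse Hamiltonians keep splitting into small components. These are simulated in parallel.
4. We match the target order by order, at polynomial cost in the order.

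Other borrowed ideas are random sparsification [15], Zeno dynamics by unitary kicks [16], the Zassenhaus factorization, and the discretized Hudson–Parthasarathy dilation with a compressed jump record [4, 10].

## 2. Conventions and samplers

Let $q\ge\max(16,k)$ be a power of two of order $\log(2+N+\Gamma+gt+1/\varepsilon)$, with a sufficiently large constant. Each site may hold $\mathrm{poly}(q)$ qubits. An error is **negligible** if it is at most $N^{O(1)}\mathrm{poly}(q)2^{-q}$. A circuit is **cheap** if it has depth $\mathrm{poly}(q)$ and $(N+S)\,\mathrm{poly}(q)$ gates and qubits.

We use two standard facts.

**(T1)** A cheap circuit can reversibly simulate $N\,\mathrm{poly}(q)$ classical processors running for $\mathrm{poly}(q)$ steps on a shared memory of size $(N+S)\,\mathrm{poly}(q)$. It can also permute $N\,\mathrm{poly}(q)$ registers of $\mathrm{poly}(q)$ qubits according to a permutation stored in a control register. Both are done with sorting networks [17].

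**(T2)** Suppose a circuit of size $\mathrm{poly}(q)$ block-encodes $B/q$, with $B$ Hermitian. Then for $|s|\le1$, the unitary $e^{-isB}$ can be implemented to error $2^{-q}$ with $\mathrm{poly}(q)$ calls and further gates, with ancillas restored [18].

For an invertible family $U(x)$, write $D[U]=iU^{-1}U'$. Then
$$D[UV]=V^{-1}D[U]V+D[V],\qquad (V^{-1}OV)'=i[D[V],V^{-1}OV].\tag{1}$$
Unitary families starting at $1$ satisfy $\|U(x)-V(x)\|\le\int_0^x\|D[U]-D[V]\|$.

A **primitive** is a contraction with a $\mathrm{poly}(q)$-bit description from which an exact block-encoding circuit is computable in time $\mathrm{poly}(q)$. For Hamiltonians, Pauli strings are the only primitives needed.

A **monomial** $\mu$ of degree $j\le q$ consists of:

- a set $X_\mu$ of between $1$ and $kj$ sites;
- a scalar of modulus at most $1$;
- a list of at most $j$ primitives supported in $X_\mu$.

Let $O_\mu$ be the scalar times the product of the primitives. The **root** of $\mu$ is $\min X_\mu$. Note that $\|O_\mu\|\le1$ and $|X_\mu|\le q^2$. Scalars are stored symbolically, as products of efficiently computable numbers.

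A **sampler** for $K$ of degree $j$ and strength $\lambda$ is a finite representation
$$K=\lambda\sum_\mu p_\mu O_\mu$$
by monomials of degree $j$, together with a classical algorithm. Given a site $v$ and fair coins, the algorithm outputs each $\mu$ with $v\in X_\mu$ with probability exactly $p_\mu$, and otherwise outputs $\bot$. In particular,
$$\sum_{\mu:\,v\in X_\mu}p_\mu\le1,\qquad\|K\|\le\lambda N.$$

Strength can be increased by rescaling the scalars. We also have a **mixing rule**. Suppose $K=\sum_\sigma\beta_\sigma K_\sigma$, where $\sigma$ ranges over some of the $b$-bit strings, $|\beta_\sigma|\le1$, and each $K_\sigma$ has strength at most $\lambda$. Drawing $\sigma$ and calling that one sampler gives a sampler for $K$ of strength $2^b\lambda$.

A tuple of monomials is **connected** if the intersection graph of their sets is connected.

**Lemma 4.** Take $r$ samplers, with probabilities $p^{(s)}$, whose degrees sum to at most $q$. There is an algorithm that, given $v$, outputs each connected tuple $(\mu_1,\dots,\mu_r)$ whose union contains $v$ with probability exactly $q^{-3r}\prod_sp^{(s)}_{\mu_s}$, and otherwise outputs $\bot$. It calls each sampler at most once and does $\mathrm{poly}(q)$ other work.

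*Proof.* Start with the explored set $\{v\}$. In each of $r$ rounds, draw $(s,e)\in[q]\times[q^2]$ uniformly. Call sampler $s$ at the $e$-th smallest explored site, and add the resulting set to the explored set. Abort on an invalid choice, a repeated $s$, or $\bot$. The explored set never exceeds $kq\le q^2$ sites.

Every connected tuple covering $v$ has one canonical exploration: always take the least unused $s$ whose set meets the explored set, at the least common site. Accept only if the choices made were canonical for the tuple obtained. This has the stated probability. ∎

A nested commutator of monomials vanishes unless they are connected, and it expands into $2^{r-1}$ signed products. Assign to each product the union of the sets. It follows that a nested commutator of $r$ sampled operators, of total degree at most $q$, has a sampler of that degree and of strength
$$(2q^3)^r\lambda_1\cdots\lambda_r.\tag{2}$$

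## 3. A coherent cubature step

Let $K$ be Hermitian, with a sampler of degree $j$ and strength $\lambda$. Put $h_\mu=(O_\mu+O_\mu^\dagger)/2$, so that $K=\lambda\sum p_\mu h_\mu$. Set
$$\eta=q^{-12},\qquad\theta=\pi/q,\qquad T=4q^3.$$

Give each site $v$ a string of coins $\omega_v$, its *seed*, and run the sampler at $v$ with these coins. Call the output $\mu$ **active** if its root is $v$ and $\log_2(1/\eta)$ further coins of the seed are all zero. Each $\mu$ is then active with probability $\eta p_\mu$. The cubature nodes $A_\omega=\sum_{\mu\text{ active}}h_\mu$ have average $(\eta/\lambda)K$.

Now hold the seeds in quantum registers. Let $Q_\mu$ project onto the seeds at the root of $\mu$ that activate $\mu$. Define
$$A=\sum_\omega|\omega\rangle\langle\omega|\otimes A_\omega=\sum_\mu Q_\mu\otimes h_\mu,\qquad\|A\|\le N.$$
Let $|+\rangle$ be the uniform superposition of one seed register. Let $\iota$ append $|+\rangle^{\otimes N}$ to the system, and write $\langle O\rangle=\iota^\dagger O\iota$. The moving frame is given by
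$$\mathcal N_v=1-|+\rangle\langle+|_v,\qquad\mathcal N=\sum_v\mathcal N_v,\qquad R=e^{i\theta\mathcal N},\qquad A_m=R^mAR^{-m}.$$

Let $f(u)=c\,\big(\sin(u/q^3)/(u/q^3)\big)^q\ge0$, with $c\le1$ chosen so that $\sum_{|m|\le T}f(m)=1$. Comparison with an integral gives
$$\sum_{|m|>T}f(m)\le\frac{2T4^{-q}}{q-1}\le2^{-q}.\tag{3}$$
With larger $m$ to the left, define
$$G(y)=\prod_{|m|\le T}e^{-iyf(m)A_m},\qquad\langle D[G](y)\rangle=\sum_{n\ge1}y^{n-1}F_n.$$
The $F_n$ are Hermitian. Define the system unitary $E(y)$ by $E(0)=1$ and $D[E]=\sum_{n\le q/j}y^{n-1}F_n$.

**Proposition 5.** Let $0\le y\le2^{-j}/48$.

(a) $F_1=(\eta/\lambda)K$. For $n\le q/j$, the operator $F_n$ has a sampler of degree $nj$ and strength $q^{9n}$. It calls the sampler of $K$ at most $n$ times and does $\mathrm{poly}(q)$ other work.

(b) $\|G(y)\iota-\iota E(y)\|$ is negligible.

(c) If the sampler of $K$ runs in time $\mathrm{poly}(q)$, a cheap circuit implements $G(y)\iota$ with negligible error.

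### Moments

Write $Q_{\mu,m}=R^mQ_\mu R^{-m}$. The expectation of a product of these projectors factorizes over roots. At one root the outer rotations fix $|+\rangle$, and consecutive projectors $Q_\mu$ are separated by operators
$$e^{i\phi\mathcal N_v}=e^{i\phi}1+(1-e^{i\phi})|+\rangle\langle+|.$$
Expand every separator. A run of projectors joined by identities has expectation $\eta p_\mu$ if they all equal $Q_\mu$, and zero otherwise. Therefore
$$\langle Q_{\mu_1,m_1}\cdots Q_{\mu_n,m_n}\rangle=\sum_\pi\kappa_\pi\,\mathbf 1[\mu\text{ is constant on each block of }\pi]\prod_{b\in\pi}\eta p_{\mu_b}.\tag{4}$$
Here $\pi$ ranges over partitions of $[n]$, and $\sum_\pi|\kappa_\pi|\le3^n$. Each $\kappa_\pi$ is efficiently computable from the roots and the $m_s$: it is zero or a product of separator coefficients.

In particular, (4) has modulus at most $3^n\prod\eta p_\mu$, where the product is over the *distinct* monomials present. This bound survives the insertion of one factor $\mathcal N_v$. That factor either annihilates an outer $|+\rangle$ or turns a separator into $e^{i\phi}(1-|+\rangle\langle+|)$.

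We deduce
$$\|\langle[A_{m_n},\dots[A_{m_1},\mathcal N_v]\dots]\rangle\|\le12^nn!,\tag{5}$$
$$\|\langle[A_{m_n},\dots[A_{m_2},A_{m_1}]\dots]\rangle\|\le N12^n(n-1)!.\tag{6}$$
Indeed, in a nonzero term of (5), the $s$-th monomial meets $v$ or an earlier set. It either repeats one of $s-1$ earlier monomials or is new. The new choices have total weight at most $\eta sq^2\le s$. Hence the tuples have total weight at most $2^nn!$. Multiplying by $2^n$ orderings and by $3^n$ gives (5). For (6), the first monomial contributes at most $N$, and the $s$-th at most $2(s-1)$.

### Proof of (a)

By (1),
$$F_n=i^{n-1}\!\!\sum_{T\ge m_1>m_2\ge\dots\ge m_n\ge-T}\!\!w(m_2,\dots,m_n)\prod_sf(m_s)\;\langle[A_{m_n},\dots[A_{m_2},A_{m_1}]\dots]\rangle,\tag{7}$$
where $w$ is the reciprocal of the product of the factorials of the multiplicities. In particular, $F_1=\langle A\rangle=(\eta/\lambda)K$.

Expand each $A_m$ into monomials and discard disconnected tuples. Then expand the commutators and apply (4). Use the mixing rule to choose the times, the ordering, the choices between $O_\mu$ and $O_\mu^\dagger$, and the partition. These cost at most $(16q^3)^n$, $2^n$, $2^n$ and $q^n$ in strength.

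What remains is a sum over connected tuples with one monomial per block, weighted by $\prod_bp_{\mu_b}$. Lemma 4 samples it at a cost of at most $q^{3n}$. The remaining scalar is efficiently computable and has modulus at most $3^n$. The total is $(192q^7)^n\le q^{9n}$. ∎

### Proof of (b)

Let $G_\infty$ be the same product taken over all $m\in\mathbb Z$. It is entire in $y$. By (3), $\|G-G_\infty\|\le N2^{-q}$ in the stated range.

We claim that the Taylor coefficients of $G_\infty$ of order $n\le q$ commute with $\mathcal N$. Each summand of $A$ acts on only one seed register. Hence
$$A_m=\sum_{r=-1}^1e^{irm\theta}A^{(r)},\qquad[\mathcal N,A^{(r)}]=rA^{(r)}.$$
In the coefficient of $y^n$, the word $A^{(r_1)}\cdots A^{(r_n)}$ is multiplied by
$$(-i)^n\sum_{m_1\ge\dots\ge m_n}w(m_1,\dots,m_n)\prod_sf(m_s)e^{ir_sm_s\theta}.$$
This sum converges absolutely, and $w$ is invariant under a common translation of the $m_s$. Words with $r:=\sum r_s=0$ commute with $\mathcal N$. So it suffices to prove the symmetry condition
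$$\sum_{u\in\mathbb Z}e^{ir\theta u}\prod_{s=1}^nf(m_s+u)=0\qquad(1\le|r|\le q).\tag{8}$$
The Fourier transform of $f$ is supported in $[-q^{-2},q^{-2}]$. That of the product is therefore supported in $[-1/q,1/q]$. The distance from $r\theta$ to $2\pi\mathbb Z$ is at least $\pi/q$. Poisson summation gives (8), proving the claim.

Since $\mathcal N\iota=0$, the Taylor coefficients of $\langle G_\infty^{-1}\mathcal NG_\infty\rangle$ vanish below order $2q+2$. By (5) and $\sum_{\mathbb Z}f\le2$, the coefficient of order $n$ has norm at most $N24^n$. The series is thus bounded by $N4^{-q}$. With $P=\iota\iota^\dagger$ we have $1-P\le\mathcal N$, so
$$\|(1-P)G\iota\|\le2N2^{-q}.\tag{9}$$
Because $\langle G\rangle$ is a square block of a finite unitary matrix, $\|\iota^\dagger G(1-P)\|$ equals the left side of (9). Also $\|D[G]\|\le N$. Inserting $P+(1-P)$ into $G'=-iG\,D[G]$ gives
$$\|\langle G\rangle'+i\langle G\rangle\langle D[G]\rangle\|\le2N^22^{-q}.$$
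By (6) and (7), $\|F_n\|\le N12^n$. Integrating the derivative of $\langle G\rangle E^\dagger$ now yields
$$\|\langle G\rangle-E\|\le2N^22^{-q}+N\sum_{n>q/j}(12y)^n\le3N^22^{-q}.$$
Together with (9), this proves (b). ∎

### Proof of (c)

The map $G\iota$ alternates the unitaries $e^{-iyf(m)A}$ with $2T$ rotations $R^{-1}$, and ends with $R^T$. The rotations are cheap, since they act separately on each seed register.

*Weighted stability.* For a set $I$ of monomials with distinct roots, put $Q_I=\prod_{\mu\in I}Q_\mu$. For any normalized input, the state $\psi$ after $l$ rotations satisfies
$$\|Q_I\psi\|\le(2l+1)^{|I|}\prod_{\mu\in I}\sqrt{\eta p_\mu}.\tag{10}$$
This holds initially, and exponentials of $A$ commute with $Q_I$. For a rotation, expand each one-site factor as above and use $\|Q_\mu|+\rangle\|=\sqrt{\eta p_\mu}$. This gives
$$\|Q_IR^{-1}\psi\|\le\sum_{J\subset I}\|Q_J\psi\|\prod_{\mu\in I\setminus J}2\sqrt{\eta p_\mu},$$
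which proves (10) by induction.

Call $\omega$ *bad* if its active monomials contain a connected set of size $q$. Such a set can be ordered so that each member after the first meets an earlier one. Hence $\sum_I\prod_{\mu\in I}p_\mu\le Nq^{3q}$, summed over these sets. By (10), at every step the probability of a bad seed is at most
$$N\big((4T+1)^2q^3\eta\big)^q\le N4^{-q}.$$
By a telescoping comparison with the ideal evolution, it suffices to implement $e^{-isA_\omega}$, for $0\le s\le1$, coherently on good $\omega$.

*The circuit.* Using (T1), run the $N$ samplers in parallel. Find the components of the active monomials by $q$ rounds of least-label propagation. Each component has fewer than $q$ monomials and at most $q^3$ sites. Different components act on disjoint sites.

Move the descriptions and system registers of each component to a workspace belonging to its least root. There, a universal circuit of size $\mathrm{poly}(q)$ block-encodes $q^{-1}\sum h_\mu$ as a linear combination of products of primitives. Scalars are rounded to $\mathrm{poly}(q)$ bits, with negligible effect.

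Apply (T2) in all workspaces at once. Then move the registers back and uncompute the classical data. This circuit is cheap and block diagonal in $\omega$, and its error on good seeds is negligible. ∎

## 4. Matching to order $q$

**Proposition 6.** Let $Y_1,\dots,Y_q$ be Hermitian. Suppose $Y_j$ has a sampler of degree $j$ and strength $\Lambda_0^j$, running uniformly in time $\mathrm{poly}(q)$, where $1\le\Lambda_0\le\mathrm{poly}(q)$. Define $U$ by $U(0)=1$ and
$$D[U]=\sum_{j\le q}x^{j-1}Y_j.$$
Then there is $x_0=1/\mathrm{poly}(q)$ such that, for $0\le x\le x_0$, a cheap circuit implements $U(x)$ with negligible error and ancillas restored.

*Proof.* Put $C=q^{28}$. We construct Hermitian operators $K_a$ with samplers of degree $a$ and strength
$$\lambda_a=\Lambda_0^aC^{3a-2}.$$
Let $E_a$ and $F_{a,n}$ be the objects that Section 3 associates with $K_a$. Set
$$V_a(x)=E_a(\lambda_ax^a/\eta),\qquad\Phi_{a,n}=(\lambda_a/\eta)^nF_{a,n}.$$
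Then $\Phi_{a,1}=K_a$, the operator $\Phi_{a,n}$ has strength $(q^{21}\lambda_a)^n$, and
$$D[V_a]=\sum_{n\le q/a}a\,x^{an-1}\Phi_{a,n}.$$

*Order conditions.* For $V=V_1\cdots V_q$, equation (1) gives
$$D[V]=\sum_a(V_{a+1}\cdots V_q)^{-1}D[V_a](V_{a+1}\cdots V_q),\tag{11}$$
$$V_a^{-1}OV_a=\sum_{l\ge0}\sum_{n_1,\dots,n_l}\frac{x^{a(n_1+\dots+n_l)}}{\prod_{s\le l}(n_1+\dots+n_s)}(i\,\mathrm{ad}\,\Phi_{a,n_l})\cdots(i\,\mathrm{ad}\,\Phi_{a,n_1})O.$$
So, for $j\le q$, the coefficient of $x^{j-1}$ in $D[V]$ is $jK_j+\Xi_j$, where
$$\Xi_j=\sum\beta\;(i\,\mathrm{ad}\,\Phi_{a_r,n_r})\cdots(i\,\mathrm{ad}\,\Phi_{a_2,n_2})\Phi_{a_1,n_1}.$$
The sum runs over sequences with
$$a_1<a_2\le\dots\le a_r,\qquad\sum_s a_sn_s=j,\qquad\nu:=\sum_s n_s\ge2.$$
The coefficients $\beta\in[0,j]$ are read off from the preceding formulas. Since $\nu\ge2$, every $a_s$ is less than $j$. We may therefore define recursively
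$$K_j=(Y_j-\Xi_j)/j.$$
These operators are Hermitian, and $D[V]-D[U]=O(x^q)$.

*Strength.* Draw $\nu\in[q]$, using $\nu=1$ for the term $Y_j/j$. That term requires strength at most $q\Lambda_0^j\le\lambda_j$. For $\nu\ge2$, a sequence is encoded by $\nu$ values in $[q]$ with cut marks, so $(2q)^\nu$ codes suffice. By mixing and (2), the required strength is at most the maximum of
$$q(2q)^\nu(2q^3)^\nu q^{21\nu}\prod_s\lambda_{a_s}^{n_s}\le C^\nu\Lambda_0^jC^{3j-2\nu}\le\lambda_j.$$

*Running time.* A call for $K_j$ either calls the sampler of $Y_j$, or calls that of $K_{a_s}$ at most $n_s$ times for each $s$. By induction, the recursion tree has at most $2j-1$ nodes, because
$$1+\sum_sn_s(2a_s-1)=2j+1-\nu\le2j-1.$$
The same count bounds the number of factors in the output scalar. Each node does $\mathrm{poly}(q)$ work. Thus all the samplers run in time $\mathrm{poly}(q)$, with one polynomial for all $j$.

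*Remainder.* Let $\Lambda=\Lambda_0C^3$, so that $C\lambda_a\le\Lambda^a$. Let $x_0=1/(8q^4\Lambda)$, and take complex $x$ with $|x|\le2x_0$.

Each $D[V_a](x)$ is a sum of terms on at most $q^2$ sites, with total norm at most $q\Lambda$ at any one site. Hence an $l$-fold nested commutator of such operators with an operator $O$ on at most $q^2$ sites has norm at most $l!(2q^3\Lambda)^l\|O\|$.

Expand the conjugations in (11) in Dyson series along $[0,x]$. The integration simplices of order $l$ have total volume at most $(q|x|)^l/l!$. Therefore
$$\|D[V](x)\|\le q^2N\Lambda\sum_{l\ge0}(2q^4\Lambda|x|)^l\le2q^2N\Lambda.$$
Also $\|D[U](x)\|\le qN\Lambda$. The difference is holomorphic and has a zero of order at least $q$ at the origin. The Schwarz lemma gives
$$\|D[V]-D[U]\|\le3q^2N\Lambda\,2^{-q}\qquad(|x|\le x_0).$$
So $\|V(x)-U(x)\|$ is negligible on $[0,x_0]$.

Finally, $\lambda_ax^a/\eta\le(\Lambda x)^a\le2^{-a}/48$. Proposition 5 therefore implements each of the $q$ factors $V_a(x)$. ∎

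**Proof of Theorem 2 for Hamiltonians.** Sample $\gamma$, and then use $2k$ coins to choose a Pauli string on $X_\gamma$. Every Pauli coefficient of $H_\gamma$ has modulus at most $gp_\gamma$. Thus $Y_1=H/g$ has a sampler of strength $4^k$. Take $Y_j=0$ for $j>1$, so that $U(x)=e^{-ixH/g}$. Use $\lceil gt/x_0\rceil$ equal steps. The total error is at most $(1+gt)N^{O(1)}\mathrm{poly}(q)2^{-q}\le\varepsilon$, by the choice of $q$. ∎

## 5. Lindbladians

Rescale time so that $g=1$, and let $M=4^q$. Give each site a *memory* whose basis states are sets of at most $q$ records $(\gamma,m)$, with $m\in[M]$. Stored as a sorted list, a memory takes $\mathrm{poly}(q)$ qubits.

The operator $a^\dagger_{\gamma,m}$ inserts $(\gamma,m)$ into the memory at $\min X_\gamma$. It gives zero if the record is already present, the memory is full, or the encoding is invalid. Define
$$B_m=\sum_\gamma(L_\gamma a^\dagger_{\gamma,m}+L_\gamma^\dagger a_{\gamma,m}),\qquad U_m(x)=e^{-ixB_m/\sqrt M-ix^2H/M},\qquad\widetilde U=U_M\cdots U_1.$$
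Note that $\|H\|\le N$ and $\|B_m\|\le2N$.

**Lemma 7.** For $0\le x\le1$, applying $\widetilde U(x)$ with empty memories and then discarding them implements $e^{x^2\mathcal L}$ with negligible diamond-norm error.

*Proof.* Steps after $m$ do not change records with time at most $m$. We may therefore measure these records after step $m$. They affect later steps only through their numbers $c_v$ in each memory.

Let $z$ be the memory state before step $m$. Let $\sum'$ run over those $\gamma$ whose memory is not full. Then
$$U_m\psi|z\rangle=\Big(1-\frac{x^2}M\big(iH+\tfrac12{\sum}'L_\gamma^\dagger L_\gamma\big)\Big)\psi|z\rangle-\frac{ix}{\sqrt M}{\sum}'L_\gamma\psi|z\cup\{(\gamma,m)\}\rangle+\chi+O(N^3M^{-3/2}),$$
where $\chi$ has two new records and norm $O(N^2/M)$.

On the system and the counters, one step is thus $\mathrm{id}+(x^2/M)\mathcal L'+O(N^4M^{-3/2})$. Here $\mathcal L'$ is the Lindbladian in which jump $\gamma$ increments its counter and is switched off when that counter equals $q$. The $M$ steps give $e^{x^2\mathcal L'}+O(N^4M^{-1/2})$.

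Let $\mathcal L''$ instead keep jumps switched on at a full counter, without incrementing it. Its system marginal evolves by $\mathcal L$.

Each counter increases at rate at most $\sum_{\gamma:\,v\in X_\gamma}\|L_\gamma\|^2\le1$. The weight $2^{c_v}$ therefore satisfies $\frac d{ds}\mathbb E\,2^{c_v}\le\mathbb E\,2^{c_v}$. Hence $\Pr[c_v=q]\le e2^{-q}$ up to time $1$. By Duhamel's formula, the evolutions under $\mathcal L'$ and $\mathcal L''$ differ by at most $2eN2^{-q}$. All these estimates hold in the presence of a reference system. ∎

It remains to put $\widetilde U$ in the form required by Proposition 6. Write
$$\mathcal B_m=i\,\mathrm{ad}\,B_m,\qquad\mathcal C_m=i\,\mathrm{ad}\,H+\tfrac12\mathcal B_m^2.$$
Define Hermitian operators by $Z_{M,j}=0$, by $Z_{m,j}=0$ for $j\le0$, and by
$$Z_{m-1,j}=Z_{m,j}+M^{-1/2}(\mathcal B_mZ_{m,j-1}+\delta_{j1}B_m)+M^{-1}(\mathcal C_mZ_{m,j-2}+2\delta_{j2}H).\tag{12}$$
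As in cubature on Wiener space, noise has degree one and time has degree two.

**Lemma 8.** For $j\le q$, the operator $Z_{m,j}$ has a $\mathrm{poly}(q)$-time sampler of degree $j$ and strength $\Lambda_0^j$, where $\Lambda_0=32\cdot4^kq^4$.

*Proof.* Unroll (12). The result is $M^{-j/2}$ times a sum over patterns of steps at times $m_1>\dots>m_r>m$. The first step is $B$ or $2H$. Each later step is $\mathcal B$, $i\,\mathrm{ad}\,H$ or $\frac12\mathcal B^2$. The steps $B$ and $\mathcal B$ have degree one, the others have degree two, and the degrees sum to $j$. Patterns can be encoded with $2j$ bits.

Expand into connected tuples of labels $\gamma$. Then expand into Pauli strings, choices of $a$ or $a^\dagger$, and orderings. Keep the sum over times inside each term. A term is then $\prod p_\gamma$ times a scalar of modulus at most $2$, a Pauli string, and an operator
$$\Omega=M^{-j/2}\sum_{m_1>\dots>m_r>m}\Theta_{\mathbf m}.$$
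Here $\Theta_{\mathbf m}$ is a product of insertions and deletions, and so is a partial permutation of the basis states.

We show that a multiple of $\Omega$ is a primitive. Suppose there are $u$ degree-one insertions, $u'$ degree-one deletions, and $w$ degree-two steps, so that $u+u'+2w=j$.

If $\Theta_{\mathbf m}|z\rangle\ne0$, each record deleted in a degree-one step already belongs to $z$, because the times are distinct. Its time is specified by a position in a sorted list. The admissible $\mathbf m$ for a given input $z$ therefore have unique codes in a set of size $s=q^{u'}M^{u+w}$. Likewise, those for a given output $z'$ have unique codes in a set of size $s'=q^uM^{u'+w}$.

Define an isometry $J$ by appending a uniform superposition of codes to $|z\rangle$ and relabelling. A valid code becomes $(0,z,\mathbf m)$, and an invalid one becomes $(1,z,\text{code})$. Define $J'$ similarly from the output side, with labels $(0,\Theta_{\mathbf m}^{-1}z',\mathbf m)$ and $(2,z',\text{code})$.

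Both relabellings are injective and efficiently invertible. Hence $J$ and $J'$ have exact circuits of size $\mathrm{poly}(q)$. As in the usual block-encoding of sparse matrices [18],
$$J'^\dagger J=(ss')^{-1/2}\sum_{\mathbf m}\Theta_{\mathbf m}=q^{-(u+u')/2}\,\Omega.$$
This operator, tensored with a Pauli string, is a primitive.

Sample the labels by Lemma 4 and the other choices by mixing. The scalar, the patterns, the Pauli and adjoint choices, the orderings, the labels and the normalization of $\Omega$ together cost at most
$$2\cdot4^j\cdot(2\cdot4^k)^j\cdot2^j\cdot q^{3j}\cdot q^j\le\Lambda_0^j.\qquad∎$$

**Lemma 9.** For $0\le x\le1/(2\Lambda_0)$, the difference $D[\widetilde U]-\sum_{j\le q}x^{j-1}Z_{0,j}$ has negligible norm.

*Proof.* Put $Z_m=\sum_{j\le q}x^{j-1}Z_{m,j}$. Lemma 8 gives $\|Z_{m,j}\|\le N\Lambda_0^j$. Taylor expansion gives
$$U_m^\dagger OU_m=O+xM^{-1/2}\mathcal B_mO+x^2M^{-1}\mathcal C_mO+O(N^3M^{-3/2}\|O\|),$$
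$$D[U_m]=M^{-1/2}B_m+2xH/M+O(N^2M^{-3/2}).$$
By (12), the defect $\Delta_m=U_m^\dagger Z_mU_m+D[U_m]-Z_{m-1}$ equals
$$x^qM^{-1/2}\mathcal B_mZ_{m,q}+M^{-1}\mathcal C_m(x^qZ_{m,q-1}+x^{q+1}Z_{m,q})+O(N^4\Lambda_0M^{-3/2}).\tag{13}$$
With $U_{<m}=U_{m-1}\cdots U_1$, equation (1) telescopes to
$$D[\widetilde U]-Z_0=\sum_mU_{<m}^\dagger\Delta_mU_{<m}.$$
The last two terms of (13) have negligible sum by the triangle inequality.

For the first term, write $B_m=\sum_v(b_{v,m}^\dagger+b_{v,m})$, where $b_{v,m}^\dagger$ collects the insertions at $v$ and has norm at most $1$. Let $\Pi_{v,m}$ project onto states whose memory at $v$ contains a record with time $m$. Then
$$b_{v,m}^\dagger=\Pi_{v,m}b_{v,m}^\dagger,\qquad\sum_m\Pi_{v,m}\le q.$$
Moreover, $\Pi_{v,m}$ commutes with $U_{<m}$ and $Z_{m,q}$, which insert and delete only records with other times.

The contribution of the first term therefore splits into $4N$ sums, each of the form $\sum_m\Pi_{v,m}O_m$ or its adjoint, with $\|O_m\|\le N2^{-q}M^{-1/2}$. By Cauchy–Schwarz,
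$$\Big\|\sum_m\Pi_{v,m}O_m\Big\|\le\Big\|\sum_m\Pi_{v,m}\Big\|^{1/2}\Big(\sum_m\|O_m\|^2\Big)^{1/2}\le\sqrt q\,N2^{-q}.\qquad∎$$

**Proof of Theorem 2.** Apply Proposition 6 with $Y_j=Z_{0,j}$. Its $x_0$ is less than $1/(2\Lambda_0)$. By Lemmas 7–9, a cheap circuit implements $e^{x^2\mathcal L}$ with negligible error for $0\le x\le x_0$. In the original time units, use $\lceil gt/x_0^2\rceil$ equal steps, resetting the ancillas between steps. The errors sum to at most $\varepsilon$, by the choice of $q$. ∎

## 6. Proofs of Theorem 1 and Corollary 3

For Theorem 1, choose $b$ with $2\Gamma\le2^b<4\Gamma$. Let $p_\gamma$ be
$$\tfrac14\big(\|H_\gamma\|/g+\|L_\gamma\|/\sqrt g\big)$$
rounded up to a multiple of $2^{-b}$. The sum of the $p_\gamma$ at each site is at most $1$. Store the terms and, for each site, the cumulative probabilities. Binary search then samples exactly. The system is $(16g,O(N+\Gamma))$-accessible, so Theorem 2 applies. Corollary 3(a) is the case $g=O(1)$ and $\Gamma=O(N)$.

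For Corollary 3(b), let $\ell=O(\log N)$ be a power of two such that $2^\ell$ exceeds the side of the cube. Given $v$, draw $s\in\{0,\dots,\ell-1\}$ uniformly. Then draw $w$ uniformly from $\{-2^{s+1}+1,\dots,2^{s+1}\}^d$. Output the pair $\{v,v+w\}$ if $2^s\le\|w\|_\infty<2^{s+1}$ and $v+w$ lies in the cube.

The probability of a pair $\{u,v\}$ is the same from either endpoint, and is at least $4^{-d}\ell^{-1}\|u-v\|_\infty^{-d}$. A constant number of further coins selects among the terms on the pair and the on-site terms. Since $\alpha\ge d$, the system is $(O(\log^2N),0)$-accessible. Theorem 2 completes the proof. ∎

## References

1. P. Dörsek, J. Teichmann, D. Velušček, *Cubature methods for stochastic (partial) differential equations in weighted spaces*, arXiv preprint (2012).
2. J. Haah, M. Hastings, R. Kothari, G. H. Low, *Quantum algorithm for simulating real time evolution of lattice Hamiltonians*, arXiv:1801.03922.
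3. J. Kitchen, *Causal query compression for Lindblad dynamics: optimal queries and nearly linear local simulation*, arXiv:2609.31312.
4. R. Trivedi, X. Yu, D. Malz, *Near-optimal quantum simulation of lattice Lindbladian dynamics*, arXiv:2609.36203.
5. Z. Shen, Y. Wu, X. Yuan, Y. Zhang, *Shallow quantum circuits for geometrically local Lindblad dynamics*, arXiv:2610.05362.
6. A. Childs, Y. Su, M. Tran, N. Wiebe, S. Zhu, *Theory of Trotter error with commutator scaling*, Phys. Rev. X 11, 011020 (2021).
7. K. Mizuta, *On the commutator scaling in Hamiltonian simulation with multi-product formulas*, arXiv:2507.06557.
8. M. Tran et al., *Locality and digital quantum simulation of power-law interactions*, Phys. Rev. X 9, 031006 (2019).
9. G. H. Low, Y. Su, Y. Tong, M. Tran, *Complexity of implementing Trotter steps*, PRX Quantum 4, 020323 (2023).
10. R. Cleve, C. Wang, *Efficient quantum algorithms for simulating Lindblad evolution*, ICALP 2017.
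11. X. Li, C. Wang, *Simulating Markovian open quantum systems using higher-order series expansion*, ICALP 2023.
12. X. Wang et al., *Lindbladian simulation with commutator bounds*, arXiv:2603.28602.
13. K. Mizuta, *Lattice Lindbladian simulation by patching and merging*, arXiv:2609.26372.
14. A. Zlokapa, R. Allen, A. Harrow, *Optimal lower bounds for Hamiltonian simulation*, arXiv:2607.19852.
15. Y. Ouyang, D. White, E. Campbell, *Compilation by stochastic Hamiltonian sparsification*, Quantum 4, 235 (2020).
16. P. Facchi, D. Lidar, S. Pascazio, *Unification of dynamical decoupling and the quantum Zeno effect*, Phys. Rev. A 69, 032314 (2004).
17. R. Beals et al., *Efficient distributed quantum computing*, Proc. R. Soc. A 469, 20120686 (2013).
18. A. Gilyén, Y. Su, G. H. Low, N. Wiebe, *Quantum singular value transformation and beyond*, STOC 2019.
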